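\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{On Dehn twists of smooth 4-manifolds after two stabilisations}
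\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dehn twist along the boundary of a punctured $K3$ surface, and hence the one along the neck of $K3\sharp K3$, becomes smoothly isotopic to the identity after connected sum with two copies of $S^2\times S^2$. By a theorem of Lin, one copy is not enough. We deduce a quantitative form of the stable triviality of boundary Dehn twists, and extend the bound two to all connected sums of simply-connected elliptic surfaces and complete intersections. The extension rests on a second result, which splits off the Torelli group of a spin $4$-manifold as a direct factor after a bounded number of stabilisations.
\end{abstract}

\maketitle

The results of Krannich and Kupers \cite{KK} on mapping class groups of simply-connected smooth $4$-manifolds involve an unspecified number of connected sums with $S^2\times S^2$. This note makes that number explicit in two situations: for the \emph{Dehn twist} along a boundary sphere, and for a part of the \emph{Torelli group}.

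\subsection*{Two stabilisations suffice}
Throughout, $X$, $M$, and $N$ denote closed oriented simply-connected smooth $4$-manifolds. We write $X^\circ$ for the complement of an open disc in $X$, and set $\Gamma(X)=\pi_0(\Diff_\partial(X^\circ))$ and $W_g=\sharp^g(S^2\times S^2)$. Extension by the identity defines the $g$-fold \emph{stabilisation} $\Gamma(X)\to\Gamma(X\sharp W_g)$.

The Dehn twist $t_X\in\Gamma(X)$ along the boundary sphere is trivial if $X$ is not spin \cite[Corollary A.5]{OP}. In general it is killed by some stabilisation, by work of Saeki \cite{Saeki} or by \cite[Theorem B]{KK}, but neither argument says which one. In the other direction, $t_{K3}$ is nontrivial by Baraglia--Konno \cite{BK} and Kronheimer--Mrowka \cite{KM}. Lin \cite{Lin} showed that the Dehn twist along the neck of $K3\sharp K3$ survives one stabilisation, so the same is true of $t_{K3}$. Our main result shows that Lin's theorem is optimal. For $k<0$, we let $\sharp^kK3$ be the sum of $|k|$ oppositely oriented $K3$ surfaces.

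\begin{bigthm}\label{thm:dehn}\,
\begin{enumerate}
\item The Dehn twist $t_{K3}$ is trivial after two stabilisations, and the Dehn twist along the neck of $K3\sharp K3$ is smoothly isotopic to the identity on $K3\sharp K3\sharp W_2$.
\item If $X\sharp W_g$ is diffeomorphic to $(\sharp^kK3)\sharp W_m$ for some $k\in\bfZ$ and $m\ge2$, then $t_X$ is trivial after $g$ stabilisations.
\end{enumerate}
\end{bigthm}

\begin{nrem}\,
\begin{enumerate}[leftmargin=*]
\item Together with \cite{Lin}, this shows that both twists in (i) need \emph{exactly two} stabilisations. To our knowledge, no explicit upper bound was known for either of them. The last remark of \cite{KK} concerns topological isotopy, and \cite{Qiu} concerns the vanishing of Bauer--Furuta invariants after two stabilisations.
\item Every spin manifold $X$ satisfies the hypothesis of (ii) for some $g$, by Rokhlin's theorem and Wall's stable classification \cite{WallSC}. So Theorem~\ref{thm:dehn} is a quantitative form of \cite[Theorem B]{KK}. Its proof uses neither pseudo-isotopy theory nor moduli spaces of manifolds.
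\item We do not obtain one bound that works for all $X$. For contractible $4$-manifolds with boundary, there are exotic diffeomorphisms that survive two stabilisations \cite{KPT}.
\end{enumerate}
\end{nrem}

\subsection*{Splitting off Torelli groups}
Let $\Tor(X)\subset\Gamma(X)$ be the kernel of the action on $\oH_2(X)$. We call an embedded $2$-sphere $S\subset X^\circ$ \emph{simple} if it has self-intersection $\pm2$ and simply-connected complement. Such a sphere has its own Dehn twist $\tau_S\in\Gamma(X)$, which acts on homology as a reflection.

\begin{bigthm}\label{thm:torelli}
Let $X$ be spin and let $g\ge1$ satisfy $g+\min(b^+(X),b^-(X))\ge9$. Then the image of the stabilisation $\Gamma(X\sharp W_g)\to\Gamma(X\sharp W_{g+1})$ is a direct product
\[T\times R,\]
where $T$ is the image of $\Tor(X\sharp W_g)$ and $R$ is generated by the images of the Dehn twists along simple spheres. The action on homology identifies $R$ with the isometry group $\Aut(\oH_2(X\sharp W_g))$.

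In particular, an element of $\Tor(X)$ that is a product of Dehn twists along simple spheres is trivial after ten stabilisations, and after two if $b^\pm(X)\ge8$.
\end{bigthm}

\begin{bigcor}\label{cor:surfaces}
If $X$ is a connected sum of simply-connected elliptic surfaces and complete intersection surfaces, each with either orientation, then $t_X$ is trivial after two stabilisations.
\end{bigcor}

\begin{nrem}\,
\begin{enumerate}[leftmargin=*]
\item Many of the twists in Corollary~\ref{cor:surfaces} are nontrivial before stabilisation \cite{BKirr,Konno}.
\item By \cite[Theorem A]{KK}, the Torelli group of the closed manifold $X$ is a quotient of the colimit over $g$ of the groups $\pi_1(\Emb(\sqcup^gD^2\times S^2,(X\sharp W_g)^\circ))$. The proof given there shows that a class killed by $g$ stabilisations comes from the $g$th term. So the term $g=2$ already accounts for the neck twist of $K3\sharp K3$, and for the products in Theorem~\ref{thm:torelli} when $b^\pm(X)\ge8$.
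\item Our main geometric tool is the isotopy theorem of Auckly--Kim--Melvin--Ruberman--Schwartz \cite{AKMRS}, which relies on Gabai's light bulb theorem \cite{Gabai}. The idea of obtaining stable isotopies of reflections from stable isotopies of spheres appears in \cite{AKMR}. Sections over orthogonal groups are constructed by light bulb methods in recent work of Liu \cite{Liu}, and we claim no priority for the mere existence of a section. What matters here is that $R$ contains all twists along simple spheres and commutes with $T$.
\end{enumerate}
\end{nrem}

We first collect what we need about the two kinds of Dehn twists, and then prove the three results in the order stated.

\subsection*{Dehn twists along spheres}
The class $t_X$ is central, has order at most two, and generates the kernel of the surjection $\Gamma(X)\to\pi_0(\Diff^+(X))$; see \cite{KK}. Whether it is trivial depends only on the unoriented diffeomorphism type of $X$.

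Rotating $S^4$ about a fixed $2$-sphere shows that the product of all boundary twists on a multiply punctured $S^4$ is trivial. Hence $t_{M\sharp N}$ is the product of the images of $t_M$ and $t_N$. Rotating one factor of $S^2\times S^2$ shows that $t_{W_1}=1$. Thus $t_{W_g}=1$ for all $g$, and stabilisation sends $t_X$ to $t_{X\sharp W_g}$ (see also \cite[Proposition 3.7]{Giansiracusa}).

\begin{lem}\label{lem:sums}
If $t_M$ and $t_N$ are trivial after two stabilisations, then so are $t_{M\sharp N}$ and $t_{\overline M}$.
\end{lem}

\begin{proof}
The twist $t_{M\sharp N\sharp W_2}$ is the product of the images of $t_M$ and $t_N$. The first factor is trivial, because the inclusion $M^\circ\subset(M\sharp N\sharp W_2)^\circ$ factors through a copy of $(M\sharp W_2)^\circ$. The second is trivial for the same reason, using the same summand $W_2$. The claim on $\overline M$ holds since $W_2$ has an orientation-reversing diffeomorphism.
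\end{proof}

The twist $\tau_S$ along a $2$-sphere $S$ of self-intersection $\pm2$ is obtained by implanting a compactly supported diffeomorphism of $T^*S^2$ into a tubular neighbourhood of $S$. This model commutes with the action of $\mathrm{O}(3)$, and its square is isotopic to the identity with compact support \cite[Section 1]{Seidel}. Since $\Diff(S^2)\simeq\mathrm{O}(3)$ and $\mathrm{Map}(S^2,\SO(2))$ is connected, the identification of the tubular neighbourhood with $T^*S^2$ is unique up to isotopy and the action of $\mathrm{O}(3)$. Thus $\tau_S$ depends only on the isotopy class of the unoriented submanifold $S\subset X^\circ$, and
\begin{equation}\label{equ:twist}
\tau_S^2=1\qquad\text{and}\qquad\varphi\tau_S\varphi^{-1}=\tau_{\varphi(S)}\quad\text{for }\varphi\in\Diff_\partial(X^\circ).
\end{equation}
On homology, $\tau_S$ acts as the reflection $r_v(x)=x-2\frac{x\cdot v}{v\cdot v}v$ in $v=[S]$.

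We call a lattice vector of square $\pm2$ a \emph{root}, and write $H$ for the hyperbolic plane with its standard basis $e,f$. An even unimodular lattice $\Lambda$ of rank at least $6$ that contains $H\oplus H$ has the following two properties.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The group $\Aut(\Lambda)$ acts transitively on the roots of square $2$, and on those of square $-2$. This is Eichler's criterion \cite[Proposition 3.3]{GHS}.
\item\label{L2} The group $\Aut(\Lambda)$ is generated by the reflections in roots. Indeed, consider the homomorphism $\Aut(\Lambda)\to(\bfZ/2)^2$ that records the effect on the orientations of maximal positive and negative definite subspaces. It maps $r_{e+f}$ and $r_{e-f}$ to a basis, and its kernel is generated by products of reflections in roots by a theorem of Kneser \cite[Satz 4]{Kneser} (see also \cite[Section 1]{GHS}).
\end{enumerate}

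For the next two lemmas, let $M=N\sharp W_1$, where $N$ is spin and has an indefinite intersection form of rank at least $4$. Then $\Lambda=\oH_2(M)$ satisfies \ref{L1} and \ref{L2}. We denote the single stabilisation by $s\colon\Gamma(M)\to\Gamma(M\sharp W_1)$.

\begin{lem}\label{lem:spheres}
Every root $v\in\Lambda$ is represented by a simple sphere $S\subset M^\circ$, and the element $\rho_v=s(\tau_S)$ depends only on $\pm v$.
\end{lem}

\begin{proof}
The diagonal and the antidiagonal of the summand $S^2\times S^2$ have squares $2$ and $-2$. Each meets a sphere $S^2\times\{*\}$ transversely in one point, so has simply-connected complement in $M$. As $N$ is indefinite, every isometry of $\oH_2(N\sharp W_1)$ is induced by a diffeomorphism \cite[Theorem 2]{WallDiff}. The first claim therefore follows from \ref{L1}.

For the second claim, we use the main theorem of \cite{AKMRS}: two closed oriented surfaces of the same genus in $M$ that have simply-connected complements and represent the same non-characteristic class are smoothly isotopic in $M\sharp W_1$, the sum being formed away from both. A root is not characteristic, since characteristic vectors of an even unimodular lattice are divisible by $2$. So two simple spheres $S_0,S_1\subset M^\circ$ representing $\pm v$ are isotopic in the closed manifold $M\sharp W_1$, as unoriented submanifolds.

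The track of this isotopy is compact and of measure zero, so it misses a small disc inside the disc that is removed to form $(M\sharp W_1)^\circ$. We expand the small disc to the large one by a diffeomorphism supported away from $S_0\cup S_1$. This yields an isotopy within $(M\sharp W_1)^\circ$, so $s(\tau_{S_0})=s(\tau_{S_1})$.
\end{proof}

Set $G=s(\Gamma(M))$ and $T=s(\Tor(M))$, and let $R\subset G$ be the subgroup generated by the elements $\rho_v$. The group $G$ acts on the summand $\Lambda\subset\oH_2(M\sharp W_1)$ with kernel $T$.

\begin{lem}\label{lem:central}\,
\begin{enumerate}
\item We have $\rho_v^2=1$ and $\varphi\rho_v\varphi^{-1}=\rho_{\varphi_*(v)}$ for all roots $v$ and all $\varphi\in G$.
\item The map $R\to\Aut(\Lambda)$ is surjective, we have $G=TR$, and $T$ commutes with $R$.
\item Every element of $R$ that acts on $\Lambda$ as $\id$ or as $-\id$ is central in $G$.
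\end{enumerate}
\end{lem}

\begin{proof}
Diffeomorphisms of $M^\circ$ take simple spheres to simple spheres, so (i) follows from \eqref{equ:twist} and Lemma~\ref{lem:spheres}. The surjectivity in (ii) is \ref{L2}, and it implies $G=TR$. By (i) and $\rho_{-v}=\rho_v$, any element of $G$ that acts as $\pm\id$ commutes with $R$. This applies to the elements of $T$, which proves (ii). It also applies to an element as in (iii), which moreover commutes with $T$ because it lies in $R$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:dehn}}
We write $t_{K3}$ as a commutator and then use Lemma~\ref{lem:central} to show that its two entries commute after two stabilisations. That $t_{K3}$ is a commutator is known from work of Y.~Lin \cite{YLin} and Lindblad \cite{Lindblad}, the latter giving explicit expressions for all complete intersections. We need a variant with more control over the entries.

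\begin{lem}\label{lem:commutator}
There are elements $\alpha,\gamma\in\Gamma(K3)$ and a class $h\in\oH_2(K3)$ of square $2$ such that
\begin{enumerate}
\item $[\alpha,\gamma]=t_{K3}$,
\item $\gamma_*=-r_h$ and $\alpha_*(h)=\pm h$, and
\item $\gamma$ is a product of Dehn twists along simple spheres.
\end{enumerate}
\end{lem}

\begin{proof}
For a sextic form $F(x,y,z)$, let $X_F=\{w^2=F(x,y,z)\}\subset\mathbf{P}(1,1,1,3)$ be the double cover of $\bfC P^2$ branched along $\{F=0\}$. This is a $K3$ surface if the branch curve is smooth. We take $X=X_{F_0}$ with $F_0=x^6+y^6-z^6$ as our model. It has two commuting orientation-preserving involutions: complex conjugation $a$, and the covering involution $c\colon w\mapsto-w$.

\smallskip
(i) Both involutions fix the point $[1:0:1:0]$. In the chart $z=1$, the functions $(y,w)$ are local coordinates at this point, and we let $D^4\subset X$ be a small round disc in these coordinates. In terms of real and imaginary parts, $a$ and $c$ act on $D^4$ by the matrices
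\[\mathrm{diag}(1,-1,1,-1)\qquad\text{and}\qquad\mathrm{diag}(1,1,-1,-1).\]
They lift to the elements $q_a=e_2e_4$ and $q_c=e_3e_4$ of $\Spin(4)$, written in the Clifford algebra, and these lifts anticommute.

Let $E\subset\Diff^+(X)\times\Spin(4)$ be the group of pairs $(\varphi,q)$ such that $\varphi|_{D^4}$ is the rotation determined by $q$. Cutting off rotations in a collar of $D^4$ shows that the projection $E\to\Spin(4)$ is a fibre bundle. Its kernel consists of the diffeomorphisms that fix $D^4$ pointwise. As $\Spin(4)$ is $1$-connected, we obtain an isomorphism $\Gamma(X)\cong\pi_0(E)$. Cutting off a path from $1$ to $-1$ in $\Spin(4)$ in the same way produces the boundary twist, so $t_X$ corresponds to the class of $(\id,-1)$. Let $\alpha$ and $\gamma$ be the classes of $(a,q_a)$ and $(c,q_c)$. The commutator of these pairs is $(\id,-1)$, which proves (i). Note that (i) remains true if we multiply $\gamma$ by the central element $t_X$.

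\smallskip
(ii) Let $h$ be Poincar\'e dual to the pullback of the hyperplane class, so that $h\cdot h=2$. The $c$-invariant part of the rational cohomology of $X$ is pulled back from $X/c=\bfC P^2$. Hence $c_*$ fixes $h$ and is $-\id$ on its orthogonal complement, that is, $c_*=-r_h$. Since $a$ covers complex conjugation on $\bfC P^2$, we have $a_*(h)=-h$.

\smallskip
(iii) Let $V$ be the vector space of sextic forms and $\Delta\subset V$ the discriminant. The surfaces $X_F$ form a smooth bundle over $V\setminus\Delta$. The maps $w\mapsto e^{i\theta/2}w$ identify $X$ with $X_{e^{i\theta}F_0}$, so $c$ is the monodromy along the loop $\theta\mapsto e^{i\theta}F_0$ with $\theta\in[0,2\pi]$.

This loop bounds a disc in $V$. We may choose the disc to meet $\Delta$ transversely in finitely many forms whose zero set has one node and no other singularity. Our loop is then homotopic in $V\setminus\Delta$ to a product of meridians around these forms and their inverses. By Picard--Lefschetz theory, the monodromy of the meridian around such a form $F$ is the Dehn twist along a vanishing sphere $S\subset X$ of square $-2$, and $X\setminus S$ is diffeomorphic to the smooth locus $X_F^{\mathrm{sm}}$ of the nodal surface $X_F$.

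We claim that $X_F^{\mathrm{sm}}$ is simply-connected. The sextic $C=\{F=0\}$ has only one node, so it is irreducible. The complement of a nodal plane curve has abelian fundamental group \cite{Deligne}, so $\pi_1(\bfC P^2\setminus C)$ is cyclic of order $6$, generated by a meridian $\mu$. The preimage $U\subset X_F^{\mathrm{sm}}$ of $\bfC P^2\setminus C$ therefore has fundamental group generated by $\mu^2$. Since $U$ is the complement of the ramification curve, the map $\pi_1(U)\to\pi_1(X_F^{\mathrm{sm}})$ is surjective. But $\mu^2$ bounds a disc transverse to the ramification curve, so the claim follows.

We isotope the vanishing spheres off $D^4$, so that they become simple spheres in $X^\circ$. Then $\gamma$ has the same image in $\pi_0(\Diff^+(X))$ as a product of Dehn twists along them. So either $\gamma$ or $\gamma t_X$ equals this product, and we take that one.
\end{proof}

We now apply Lemma~\ref{lem:central} to $M=K3\sharp W_1$, for which $\Lambda=\oH_2(K3)\oplus H$ and $G\subset\Gamma(K3\sharp W_2)$. Let $\bar\alpha,\bar\gamma\in G$ be the two-fold stabilisations of $\alpha$ and $\gamma$. Simple spheres in $K3^\circ$ remain simple in $M^\circ$, so $\bar\gamma\in R$. Consider the element
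\[\zeta=\bar\gamma\,\rho_h\,\rho_{e+f}\,\rho_{e-f}\in R.\]
It acts on $\oH_2(K3)$ as $(-r_h)r_h=-\id$ and on $H$ as $r_{e+f}r_{e-f}=-\id$. By Lemma~\ref{lem:central}\,(iii), it is central in $G$. The element $\bar\alpha$ preserves each of the roots $h$, $e+f$, and $e-f$ up to sign, so by Lemma~\ref{lem:central}\,(i) it commutes with $\rho_h$, $\rho_{e+f}$, and $\rho_{e-f}$. Hence $\bar\alpha$ commutes with $\bar\gamma$, and
\[t_{K3\sharp W_2}=[\bar\alpha,\bar\gamma]=1.\]

The neck twist on $K3\sharp K3\sharp W_2$ is the extension by the identity of the stabilisation of $t_{K3}$ to $(K3\sharp W_2)^\circ$, so it is trivial as well. This proves part (i) of Theorem~\ref{thm:dehn}. By Lemma~\ref{lem:sums}, the boundary twist of $(\sharp^kK3)\sharp W_m$ is then trivial for all $k\in\bfZ$ and $m\ge2$. Part (ii) follows, since the $g$-fold stabilisation of $t_X$ is $t_{X\sharp W_g}$.\qed

\subsection*{Proof of Theorem~\ref{thm:torelli}}
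We apply Lemma~\ref{lem:central} to $M=X\sharp W_g$ and $N=X\sharp W_{g-1}$. It shows that $G$ is generated by the commuting subgroups $T$ and $R$, and that there is a central extension
\begin{equation}\label{equ:extension}
1\lra T\cap R\lra R\lra\Aut(\Lambda)\lra1.
\end{equation}
We have to show that $T\cap R$ is trivial. By the classification of indefinite even unimodular lattices, $\Lambda$ has $H^{\oplus9}$ as a summand. Let $e_1,f_1$ and $e_2,f_2$ be standard bases of two of these hyperbolic planes. The reflections in the four mutually orthogonal roots $e_i\pm f_i$ generate a subgroup $A\cong(\bfZ/2)^4$ of $\Aut(\Lambda)$.

\begin{lem}\label{lem:H2}
The map $\oH_2(A)\to\oH_2(\Aut(\Lambda))$ on integral group homology is surjective.
\end{lem}

\begin{proof}
The flat bundle over $\mathrm{B}\Aut(\Lambda)$ with fibre $\Lambda\otimes\bfR$ is the sum of a positive definite subbundle $V^+$ and a negative definite subbundle $V^-$. The classes $w_2(V^+)$, $w_2(V^-)$, and $w_1(V^+)w_1(V^-)$ define a homomorphism $\oH_2(\Aut(\Lambda))\to(\bfZ/2)^3$. The commuting pairs
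\[(r_{e_1+f_1},r_{e_2+f_2}),\qquad(r_{e_1-f_1},r_{e_2-f_2}),\qquad(r_{e_1+f_1},r_{e_1-f_1})\]
define three maps from the torus to $\mathrm{B}A$. Over each torus, a reflection in a positive (respectively negative) root contributes to $V^+$ (respectively $V^-$) a M\"obius line bundle pulled back from its circle factor, and all other summands are trivial. So the three tori map to the standard basis of $(\bfZ/2)^3$. It thus suffices to prove that $\oH_2(\Aut(\Lambda))$ has at most $8$ elements.

We first reduce to a hyperbolic lattice, by the device used in the proof of \cite[Lemma 4]{KK}. By \cite[Theorem B]{Friedrich}, applied to the ring $\bfZ$ of unitary stable rank $2$, the map $\Aut(L)\to\Aut(L\oplus H)$ is an isomorphism on $\oH_k$ if $L$ is an even lattice with $n$ hyperbolic summands and $k<(n-4)/2$. For $k=2$ this holds once $n\ge9$. If $\ell$ is the rank of $\Lambda$, then $\Lambda\oplus(-\Lambda)\cong H^{\oplus\ell}$, so the composition
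\[\Aut(\Lambda)\lra\Aut(\Lambda\oplus(-\Lambda))\lra\Aut(\Lambda\oplus(-\Lambda)\oplus\Lambda)\]
is an isomorphism on $\oH_2$. Hence $\oH_2(\Aut(\Lambda))$ embeds into $\oH_2(\Aut(H^{\oplus\ell}))$.

The elementary subgroup $\Omega\subset\Aut(H^{\oplus\ell})$ is perfect and normal with quotient $(\bfZ/2)^2$ \cite[5.3.8, 9.2.8]{HO}. It is the image of the Steinberg group of type $D_\ell$ under the composition
\[\mathrm{St}(D_\ell,\bfZ)\lra\Spin_{2\ell}(\bfZ)\lra\Aut(H^{\oplus\ell}),\]
whose middle term is the simply-connected Chevalley group. The first map has kernel of order two \cite{Behr}, and the second has kernel $\{\pm1\}$. Since $\ell\ge5$, the Steinberg group has trivial Schur multiplier \cite{vdKS}. The five-term exact sequence therefore gives $|\oH_2(\Omega)|\le4$. Finally, $\oH_1(\Omega)=0$ and $\oH_2((\bfZ/2)^2)\cong\bfZ/2$, so the Lyndon--Hochschild--Serre spectral sequence gives $|\oH_2(\Aut(H^{\oplus\ell}))|\le8$.
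\end{proof}

The central extension \eqref{equ:extension} yields an exact sequence
\[\oH_2(R)\lra\oH_2(\Aut(\Lambda))\lra T\cap R\lra\oH_1(R)\lra\oH_1(\Aut(\Lambda)).\]
By Lemma~\ref{lem:central}\,(i), the four elements $\rho_{e_i\pm f_i}$ commute and square to the identity. So the inclusion of $A$ lifts to a homomorphism $A\to R$, and the first map in the sequence is surjective by Lemma~\ref{lem:H2}.

By \ref{L1} and Lemma~\ref{lem:central}, every generator $\rho_v$ is conjugate in $R$ to $\rho_{e_1+f_1}$ or $\rho_{e_1-f_1}$. Hence $\oH_1(R)$ is generated by two elements of order at most two. Their images are independent in the quotient $(\bfZ/2)^2$ of $\Aut(\Lambda)$ from \ref{L2}, so the last map in the sequence is injective. We conclude that $T\cap R=1$, so $G=T\times R$ and $R\cong\Aut(\Lambda)$.

If an element of $\Tor(X)$ is a product of Dehn twists along simple spheres, then its $(g+1)$-fold stabilisation lies in $T\cap R$ and is therefore trivial. We can always take $g=9$, and we can take $g=1$ if $b^\pm(X)\ge8$.\qed

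\subsection*{Proof of Corollary~\ref{cor:surfaces}}
By Lemma~\ref{lem:sums}, it suffices to treat a single surface $X$ with its complex orientation. We may assume that $X$ is spin, since otherwise $t_X=1$ \cite[Corollary A.5]{OP}.

\subsubsection*{Elliptic surfaces}
A simply-connected spin elliptic surface $X$ has signature $-16k$ and second Betti number $24k-2$ for some $k\ge1$. By \cite{Gompf}, the manifold $X\sharp W_1$ is diffeomorphic to a connected sum of copies of $K3$ and $S^2\times S^2$. Comparing signatures and Betti numbers gives
\begin{equation}\label{equ:dissolve}
X\sharp W_1\cong(\sharp^kK3)\sharp W_k,
\end{equation}
so Theorem~\ref{thm:dehn}\,(ii) applies with $g=2$.

\subsubsection*{Complete intersections}
Let $X\subset\bfC P^{n+2}$ have multidegree $2\le d_1\le\dots\le d_n$. Its canonical bundle is $\mathcal{O}_X(k)$ with $k=\sum d_i-n-3\ge-2$. The hyperplane class is primitive and $X$ is spin, so $k$ is even. If $k=-2$, then $X$ is the quadric $S^2\times S^2$. If $k=0$, then $X$ is a $K3$ surface. We may thus assume $k\ge2$.

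In this case $p_g(X)\ge h^0(\mathcal{O}_X(1))\ge4$, so $b^+(X)=2p_g(X)+1\ge9$. The signature $\frac13(n+3-\sum d_i^2)\prod d_i$ is not positive, so $b^-(X)\ge9$ as well. By Theorem~\ref{thm:torelli}, it remains to prove the following lemma.

\begin{lem}
If $k\ge2$, then $t_X$ is a product of Dehn twists along simple spheres.
\end{lem}

\begin{proof}
The diffeomorphism type of $X$ depends only on the multidegree. We may therefore take $X$ to be a smooth member of a Lefschetz pencil $\{X_\lambda\}_{\lambda\in\bfC P^1}$ of hypersurface sections of degree $d=d_n$ on a smooth threefold $Y\subset\bfC P^{n+2}$, which is a complete intersection of multidegree $(d_1,\dots,d_{n-1})$. Note that $Y$ is simply-connected.

A point $p$ of the base curve $B$ of the pencil defines a section of the associated Lefschetz fibration over $\bfC P^1$, and this section avoids the critical points. The lines $T_pX_\lambda/T_pB$ in the plane $T_pY/T_pB$ form the tautological bundle, so the vertical tangent bundle has Chern number $-1$ along the section. Cut $\bfC P^1$ into two discs, the first of which contains all critical values, and frame the vertical tangent bundle along the section over each disc. Each framing lifts the monodromy along the common boundary to $\Gamma(X)$. The first lift is a product of Dehn twists along vanishing spheres, and the second is trivial. As the Chern number is odd, the two framings differ by the nontrivial element of $\pi_1(\SO(4))$, so the two lifts differ by $t_X$. Hence $t_X$ is a product of Dehn twists along vanishing spheres.

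It remains to see that these spheres have simply-connected complements. Each complement is diffeomorphic to the smooth locus of a section of $Y$ of degree $d$ whose only singularity is one node. The pairs $(q,X')$ of a point $q\in Y$ and a section $X'$ of degree $d$ that is singular at $q$ form a projective bundle over $Y$. Those for which $q$ is a node and the only singularity form a Zariski open subset, which is therefore connected. Over this subset the manifolds $X'\setminus\{q\}$ form a locally trivial family, as one sees by blowing up $q$. So it suffices to find one such pair with $X'\setminus\{q\}$ simply-connected.

Fix a general point $q\in Y$. The forms of degree $d$ that vanish to second order at $q$ define a morphism from $Y\setminus\{q\}$ to a projective space, and we claim that it has finite fibres. For $d\ge3$ it is injective. For $d=2$ its fibres are the intersections of $Y\setminus\{q\}$ with the lines through $q$. In this case the canonical bundle $\mathcal{O}_Y(k-2)$ of $Y$ is nef, so $Y$ is not uniruled and contains no line through the general point $q$. This proves the claim.

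A general such form cuts out a surface $X'$ that has a node at $q$ and, by Bertini's theorem, is smooth elsewhere. Now, for a morphism with finite fibres from a smooth connected threefold to a projective space, the inclusion of the preimage of a general hyperplane induces an isomorphism on fundamental groups \cite[Part II, Section 1.2]{GM}. Hence $\pi_1(X'\setminus\{q\})\cong\pi_1(Y\setminus\{q\})=1$.
\end{proof}

\begin{rem}
By \eqref{equ:dissolve} and Theorem~\ref{thm:dehn}\,(ii), one stabilisation already kills $t_X$ if $X$ is a simply-connected spin elliptic surface of signature at most $-32$. Konno \cite{Konno} has shown that $t_{E(8j+2)}$ is nontrivial for all $j\ge0$. So these twists need exactly one stabilisation for $j\ge1$, and exactly two for $j=0$.
\end{rem}

\end{document}
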